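# Entropy, Duality and Smooth Solutions in Cross Diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a family of two-species reaction-cross diffusion systems has global classical solutions, for large data and in every space dimension. The diffusion rates are concave or linear powers, and both cross diffusions are present and dominate self diffusion. The family contains the Shigesada–Kawasaki–Teramoto model with arbitrarily small positive self diffusion. For general concave rates and weak self diffusion, we show that solutions stay smooth as long as they stay bounded. The proofs combine entropy and duality with the convexity of Riemann invariants.

## 1 Introduction

Two competing species, with densities $u_1$ and $u_2$, occupy a smooth bounded connected open set $\Omega\subset\mathbb R^N$, $N\ge1$. Individuals move faster where either species is abundant. This model goes back to Shigesada, Kawasaki and Teramoto [SKT]. In the notation of Desvillettes, Lepoutre and Moussa [DLM], it reads, for $\{i,j\}=\{1,2\}$,
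$$
\partial_tu_i-\Delta\big[u_i\big(d_{ii}(u_i)+a_{ij}(u_j)\big)\big]=u_i\big(r_i-s_{ii}(u_i)-s_{ij}(u_j)\big)=:R_i,\tag{1.1}
$$
$$
\partial_nu_i=0\ \text{ on }\partial\Omega,\qquad u_i(0,\cdot)=u_i^{in}.\tag{1.2}
$$
We write $a_{ii}(x)=x\,d_{ii}(x)$, $p_i=d_{ii}(u_i)+a_{ij}(u_j)$, $F_i=u_ip_i$ and $J=\mathrm DF$, where $\mathrm D$ denotes differentiation in $u$. All coefficients are continuous on $[0,\infty)$ and smooth on $(0,\infty)$. They satisfy the following assumptions, called **H**.

- **H1** The constants $r_i$ and the competition terms $s_{ii},s_{ij}$ are nonnegative.
- **H2** For $i\ne j$, $a_{ij}$ is concave, $a_{ij}(0)=0$ and $a_{ij}'>0$.
- **H3** $d_{ii}$ is nondecreasing and $d_{ii}(0)>0$. For some $\beta\in(0,1)$, we have $d_{ii}'(x)+a_{ij}'(x)\le Cx^{\beta-1}$ on $(0,1]$.

The basic example is
$$
d_{ii}(x)=D_i+A_{ii}x^\alpha,\quad a_{ij}(x)=A_{ij}x^\alpha,\qquad 0<\alpha\le1,\quad D_i,A_{12},A_{21}>0,\quad A_{ii}\ge0.\tag{1.3}
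$$

**Definition 1.1.** Data $u^{in}$ are *admissible* if they are positive on $\overline\Omega$ and belong to $W^{1,m}(\Omega)^2$ for some $m>\max(N,2)$. By Amann's theory [A], problem (1.1)–(1.2) then has a unique maximal positive solution in $C([0,T^*);W^{1,m})\cap C^\infty((0,T^*)\times\overline\Omega)$. We call it the *classical solution*.

Our main result is the following.

**Theorem 1.2.** *Let $N\ge1$. Assume **H1**, and let the rates be given by (1.3), with*
$$
(1+\alpha)A_{11}<A_{21},\qquad(1+\alpha)A_{22}<A_{12},\qquad\text{and}\quad A_{11}+A_{22}>0\ \text{ if }\alpha=1.\tag{1.4}
$$
*Assume that all competition terms are bounded by $C(1+x^\sigma)$ for some $\sigma<1+\alpha$. Then, for all admissible data, the classical solution is global: $T^*=+\infty$.*

Its proof uses a continuation criterion which holds for many more rates.

**Theorem 1.3.** *Let $N\ge 1$. Assume **H** and one of the following conditions:*

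*(a) $a_{ii}''<2a_{ji}'$ on $(0,\infty)$ for $\{i,j\}=\{1,2\}$;*

*(b) the rates are given by (1.3) with $\alpha=1$, and $(A_{11},A_{22})\ne(A_{21},A_{12})$.*

*If the data are admissible and $T^*<\infty$, then the classical solution is unbounded on $[0,T^*)\times\Omega$.*

Let us comment on these statements. For the rates (1.3) with $\alpha<1$, the main theorem of [DLM] gives a global weak solution. Under (1.4), Theorem 1.2 gives a smooth and unique solution. It allows every power-law competition admitted in [DLM], as well as faster ones. For example, it applies to
$$
\begin{aligned}
\partial_tu_1-\Delta[(D_1+A_{12}u_2^\alpha)u_1]&=u_1(r_1-S_{11}u_1-S_{12}u_2),\\
\partial_tu_2-\Delta[(D_2+A_{21}u_1^\alpha)u_2]&=u_2(r_2-S_{21}u_1-S_{22}u_2),
\end{aligned}
$$
with $0<\alpha<1$ and arbitrary positive coefficients. For $\alpha=1$, it applies to the original SKT model whenever $2A_{11}<A_{21}$, $2A_{22}<A_{12}$ and one self diffusion coefficient is positive. There is no relation between $D_1$ and $D_2$, and $\Omega$ need not be convex. Condition (a) holds for all cross diffusions satisfying **H** when the $d_{ii}$ are constant.

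The results have limits. Our data are more regular than the $L^2$ data of [DLM], and our bounds are not uniform in time. For unequal exponents, and for $\alpha=1$ with $A_{11}=A_{22}=0$, we prove only Theorem 1.3.

We now place these results in the literature. Global weak solutions were constructed in [CJ] for linear rates, in [DLM] for concave rates, and in [DLMT, LM, CDJ] for more general rates or more species. Global smooth solutions are known for triangular systems, in which one cross diffusion is absent [HNP, BDD, B]. For the full system, the results we know of require one of the following:

- cross diffusion that is small, or controlled by self diffusion [D, Y];
- equal rates [LW, L], as in the result of Lou and Winkler for $D_1=D_2$ on convex domains with $N\le3$;
- small data [DM].

To our knowledge, Theorem 1.2 is the first result for large data, unequal rates and dominant cross diffusion in both equations. The preprint [J] announces $L^\infty$ bounds for weak solutions. The proof of its Lemma 9 equates $\sup(fg)$ with $\sup f\,\sup g$, and we do not use it.

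For bounded solutions, partial regularity was proved in [BRZ], following [GS]. Wiegner [W] and Le and Nguyen [LN] obtained everywhere regularity under structural conditions, by means of an auxiliary scalar function of the unknowns. Section 4.2 is a version of their idea, and case (b) may overlap with their results for some coefficients.

We borrow several other tools. The entropy is that of [DLM], and the duality estimate originates in [PS]. Uniform bounds on $\Delta^{-1}u_i$ are exploited in [CGV, BDD]. Convex level sets of Riemann invariants underlie the invariant regions of [CCS], and Küfner [K] applied invariant regions to the SKT model.

Two observations drive the proof. First, concavity of the $a_{ij}$ makes one Riemann invariant a strict supersolution of a scalar equation. Second, for power laws the other invariant, corrected by a potential, forces a large solution towards a ray. On this ray the system reduces to the porous medium equation.

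Section 2 collects the algebraic structure and some known results. Section 3 proves two local estimates, and Section 4 deduces Theorem 1.3. Section 5 contains the duality estimate and the confinement near a ray. Theorem 1.2 is proved in Section 6.

## 2 Preliminaries

### 2.1 Entropy structure

Define $h_i$ by $h_i''(x)=a_{ji}'(x)/x$ and $h_i(1)=h_i'(1)=0$. Set $H(u)=h_1(u_1)+h_2(u_2)$ and
$$
G(u)=\mathrm DH\cdot F-a_{12}(u_2)a_{21}(u_1)-\int_0^{u_1}a_{21}'d_{11}-\int_0^{u_2}a_{12}'d_{22}.
$$
Then $\mathrm DG=\mathrm DH\,J$. By **H3**, the functions $H$, $G$ and $u_ih_i'(u_i)$ are bounded on $(0,M]^2$ for every $M$. On this set we also have $\mathrm D^2H\ge cI$. Positive solutions satisfy
$$
\partial_tH(u)-\Delta G(u)+\mathcal D=\mathrm DH(u)\cdot R,\qquad\mathcal D=\sum_k\partial_ku\cdot \mathrm D^2H\,J\,\partial_ku.\tag{2.1}
$$
The matrix $\mathrm D^2H\,J$ is symmetric, with diagonal entries $(a_{ii}'+a_{ij})a_{ji}'/u_i$ and off-diagonal entry $a_{12}'a_{21}'$. Since $xa_{ij}'\le a_{ij}$, we get, as in [DLM],
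$$
\mathcal D\ge\sum_i\frac{a_{ii}'(u_i)a_{ji}'(u_i)}{u_i}|\nabla u_i|^2+4\Big|\nabla\sqrt{a_{12}(u_2)a_{21}(u_1)}\Big|^2.\tag{2.2}
$$
In particular, $\mathcal D\ge c|\nabla u|^2$ when $u\in(0,M]^2$.

### 2.2 Properties of the diffusion matrix

**Proposition 2.1.** *On $(0,\infty)^2$, $J$ has eigenvalues $0<\lambda_-<\lambda_+$. The components of the eigenvector $e_+$ have the same strict sign, and those of $e_-$ have opposite strict signs. Under (a) or (b), one of the two fields $e=e_\pm$ satisfies everywhere*
$$
\det\big(e,\mathrm D^2F(e,e)\big)\ne0.\tag{2.3}
$$

*Proof.* The entries of $J$ are positive, and $J_{11}J_{22}>a_{12}a_{21}\ge J_{12}J_{21}$. This gives the first two assertions. For $e=(x,y)$, the determinant in (2.3) equals, up to sign,
$$
(a_{11}''-2a_{21}')x^2y-(a_{22}''-2a_{12}')xy^2+u_1a_{12}''y^3-u_2a_{21}''x^3 .
$$
Under (a), this is negative for $x<0<y$.

Under (b), it equals $2xy[(A_{11}-A_{21})x-(A_{22}-A_{12})y]$. If $(A_{11}-A_{21})(A_{22}-A_{12})\ge0$, it does not vanish for $xy<0$. Otherwise it does not vanish for $xy>0$. ∎

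Let $(\lambda,e)$ and $(\lambda',e')$ be the two eigenpairs, in either order. A *Riemann invariant* for $\lambda$ is a smooth function $w$ with $\mathrm Dw\ne0$ and $\mathrm Dw\cdot e'=0$. It satisfies $\mathrm Dw\,J=\lambda\,\mathrm Dw$. Put $\mathcal Q=\mathrm Dw\cdot\mathrm D^2F-\lambda\mathrm D^2w$. The chain rule gives
$$
\partial_tw(u)-\operatorname{div}(\lambda\nabla w(u))=-\sum_k\mathrm D^2w(\partial_ku,J\partial_ku)+\mathrm Dw\cdot R,\tag{2.4}
$$
$$
\partial_tw(u)-\lambda\Delta w(u)=\sum_k\mathcal Q(\partial_ku,\partial_ku)+\mathrm Dw\cdot R.\tag{2.5}
$$

**Lemma 2.2.** *The symmetric form $\mathcal Q$ satisfies*
$$
\begin{gathered}
\mathcal Q(e',e')=-\lambda'\mathrm D^2w(e',e')=\frac{\lambda'}{\lambda'-\lambda}\,\mathrm Dw\cdot\mathrm D^2F(e',e'),\\
\mathcal Q(e',e)=\frac{\lambda'}{\lambda'-\lambda}(\mathrm D\lambda\cdot e')(\mathrm Dw\cdot e),\qquad
\mathcal Q(e,e)=(\mathrm D\lambda\cdot e)(\mathrm Dw\cdot e)-\lambda\mathrm D^2w(e,e).
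\end{gathered}
$$

*Proof.* Differentiating $\mathrm Dw\,J=\lambda\,\mathrm Dw$ gives
$$
\mathcal Q(\xi,\zeta)=(\mathrm D\lambda\cdot\xi)(\mathrm Dw\cdot\zeta)-\mathrm D^2w(\xi,J\zeta).
$$
The choice $(e',e')$, together with the definition of $\mathcal Q$, gives the first line. Comparing the choices $(e,e')$ and $(e',e)$ gives $\mathcal Q(e',e)$. The choice $(e,e)$ gives the last formula. ∎

### 2.3 Localization

Let $Q_\rho(t,x)=(t-\rho^2,t]\times B_\rho(x)$. We omit the vertex when it is the origin or is clear from the context. We write $\langle f\rangle_\rho$ for the mean of $f$ over $Q_\rho$, and
$$
[f]_\rho=\langle|f|^2\rangle_\rho^{1/2},\qquad E(f;\rho)=[f-\langle f\rangle_\rho]_\rho .
$$

Near $\partial\Omega$ we use boundary normal coordinates and extend $u$ evenly. By (1.2), the extension is $C^2$ in space. It solves (1.1) with $\Delta$ replaced by the Laplace–Beltrami operator $\Delta_g$ of a Lipschitz metric. Thus finitely many charts, in which $\frac12I\le g\le2I$ and $|\nabla g|\le C$, contain a ball of fixed radius $4r_0$ around every point of $\overline\Omega$. The identities above hold in these charts, with derivatives taken with respect to $g$.

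**Definition 2.3.** Let $0<\nu\le1$. A *$\nu$-solution* is a positive function, $C^1$ in time and $C^2$ in space, such that
$$
\partial_tu_i=\Delta_gF_i(u)+R_i,\qquad|R_i|\le\nu u_i,\qquad\tfrac12I\le g\le2I,\qquad|\nabla g|\le\nu,
$$
for some functions $R_i$ and some metric $g=g(x)$.

Parabolic rescaling from $Q_\rho$ to $Q_1$, with $\rho\le1$, turns a $\nu$-solution into a $\rho\nu$-solution. It turns a bounded solution of (1.1) into a $C\rho$-solution. When $\nu\to0$, the metrics converge along a subsequence to a constant metric, whose Laplacian we denote by $\Delta_\infty$.

Testing (2.1) with a cut-off shows that a $\nu$-solution in $Q_1$ with values in $(0,M]^2$ satisfies
$$
\iint_{Q_\rho}\mathcal D\le C(M,\rho),\qquad\rho<1.\tag{2.6}
$$

**Lemma 2.4.** *Let $\partial_ty_k=\Delta_{g_k}Y_k+f_k$ in $Q_1$, with $y_k,Y_k,f_k$ bounded in $L^2$ and $g_k$ as above. Suppose that $y_k-\tilde y_k\to0$ in $L^2$, with $\nabla\tilde y_k$ bounded in $L^2$. Then $(y_k)$ is relatively compact in $L^2(Q_\rho)$ for $\rho<1$.*

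*Proof.* Mollify $\sqrt{\det g_k}\,y_k$ in space at scale $\varepsilon$. By the equation, the resulting sequence is bounded in $H^1(Q_\rho)$. The error in $L^2(Q_\rho)$ is at most $C\varepsilon+o(1)$ as $k\to\infty$. ∎

**Remark 2.5.** Under (1.4), let $F^\varepsilon$ be the flux (1.3) with $(D_1,D_2)$ replaced by $\varepsilon\in[0,1]^2$. Then $H$ does not depend on $\varepsilon$, $G$ is affine in $\varepsilon$, and $\det J>0$ on $(0,\infty)^2$ even for $\varepsilon=0$. Consequently (2.6), and the proof of Proposition 3.1 below, hold uniformly for these fluxes.

### 2.4 Four standard results

In the first two statements, the leading coefficients are bounded and uniformly elliptic, and the other coefficients are bounded. Constants depend only on the corresponding bounds and on the cylinders.

**(S1)** [Li, Chapter VI]. Bounded weak solutions of $\partial_tZ=\partial_k(a^{kl}\partial_lZ)+b\cdot\nabla Z$ in $Q_1$ satisfy a Hölder estimate in $Q_{3/4}$. Nonnegative supersolutions satisfy, for $0<\vartheta<1/2$,
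$$
\iint_{(-3/4,-\vartheta^2)\times B_{3/4}}Z\le C_\vartheta\inf_{Q_{\vartheta/2}}Z .
$$

**(S2)** [GK, main theorem]. Let $y\ge0$ solve $\partial_ty=\partial_{kl}(a^{kl}y)-\partial_k(b^ky)+cy$ in $Q_{4r}$, with $r\le1$ and $a^{kl}$ symmetric and Hölder continuous. Then
$$
\sup_{(-3r^2,-2r^2)\times B_{r/3}}y\le C\inf_{(-r^2,0)\times B_{r/3}}y,
$$
where $C$ also depends on the Hölder norm of the $a^{kl}$.

**(S3)** [DF], [V, Chapter 7]. A bounded nonnegative solution of $\partial_ty=\Delta y^{1+\alpha}$ in $Q_1$, with $\nabla y\in L^2$, satisfies a Hölder estimate in $Q_{1/2}$ depending only on $N$, $\alpha$ and $\sup y$. By scaling, a bounded nonnegative solution on $(-\infty,0]\times\mathbb R^N$ with $\nabla y\in L^2_{loc}$ is constant.

**(S4)** If $T^*<\infty$, the classical solution cannot both stay in a compact subset of $(0,\infty)^2$ and be uniformly Hölder continuous on $[T^*/2,T^*)\times\overline\Omega$.

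Indeed, $V=F(u)$ would solve $\partial_tV=J(u)\Delta V+J(u)R$ with $\partial_nV=0$. The coefficients are uniformly continuous, and each frozen problem decouples into two heat equations. Maximal regularity [DHP] gives $V\in W^{2,1}_q$ up to $T^*$, for all finite $q$. Hence $\nabla u=J^{-1}\nabla V$ is uniformly Hölder continuous, and the solution extends beyond $T^*$ by [A].

## 3 Local estimates

In this section, solutions take values in $(0,M]^2$, and constants may depend on $M$.

### 3.1 Away from the axes

**Proposition 3.1.** *Let $K\subset(0,\infty)^2$ be compact. There are $\delta_1,C>0$ with the following property. If $u$ is a $\nu$-solution in $Q_1$, $\langle u\rangle_1\in K$ and $\delta:=E(u;1)+\nu\le\delta_1$, then*
$$
E(u;\rho)\le C\rho^{1/2}\delta\quad(0<\rho\le1),\qquad|u(0)-\langle u\rangle_1|\le C\delta .
$$

*Proof.* Let $K'\subset(0,\infty)^2$ be a compact neighbourhood of $K$, at distance $2\varrho$ from the axes. Suppose that $a=\langle u\rangle_1\in K'$. The functions
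$$
H_a=H(u)-H(a)-\mathrm DH(a)\cdot(u-a),\qquad G_a=G(u)-G(a)-\mathrm DH(a)\cdot(F(u)-F(a))
$$
are bounded and vanish to second order at $a$. Hence $H_a$ is comparable to $|u-a|^2$, and $|G_a|\le C|u-a|^2$. They satisfy (2.1) with right-hand side $(\mathrm DH(u)-\mathrm DH(a))\cdot R$, which is bounded by $C\nu|u-a|$. A cut-off gives
$$
\sup_{-9/16<t\le0}\int_{B_{3/4}}|u-a|^2+\iint_{Q_{3/4}}\mathcal D\le C\delta^2 .
$$
Where $|u-a|\le\varrho$, the matrix $\mathrm D^2H\,J$ is uniformly positive definite, so $\mathcal D\ge c|\nabla u|^2$.

Put $y=(u-a)/\delta$. The function $\min(|u-a|,\varrho)/\delta$ is comparable to $|y|$, and it is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$. Therefore $y$ is bounded in $L^{2+4/N}(Q_{3/4})$.

Take a sequence of such solutions with $\delta\to0$. Let $\zeta$ be a smooth cut-off in $\mathbb R^2$, supported in the ball of radius $\varrho$ and equal to $1$ near $0$. Then $\tilde y=\zeta(u-a)y$ has bounded gradient in $L^2(Q_{3/4})$. Moreover $y-\tilde y$ is supported in a set of measure $O(\delta^2)$, so it tends to $0$ in $L^2$. By Lemma 2.4, a subsequence of $y$ converges in $L^2(Q_{2/3})$.

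Since $|F(u)-F(a)-J(a)(u-a)|\le C|u-a|^2$, the limit solves
$$
\partial_ty=J(a_\infty)\Delta_\infty y+f,\qquad|f|\le2M,\qquad a_\infty\in K'.
$$
Diagonalizing $J(a_\infty)$ and using interior estimates for the heat equation, we get $E(y;\theta)\le C_0\theta$ for $\theta\le1/2$. The constant $C_0$ does not depend on the sequence.

Fix $\theta$ with $(C_0+1)\theta<\theta^{1/2}$. Arguing by contradiction, we conclude that
$$
E(u;\theta)+\theta\nu\le\theta^{1/2}\big(E(u;1)+\nu\big)
$$
whenever $\delta$ is small enough. We iterate this inequality. At step $k$ the mean moves by at most $C\theta^{k/2}\delta$, so it stays in $K'$ if $\delta_1$ is small. Both estimates follow. ∎

### 3.2 Near the axes

Here $F$ need not be smooth. We treat the two equations separately, with a local duality argument.

**Lemma 3.2.** *Let $0<c_0<c_1$. There are $\theta\in(0,1/2)$ and $\delta,C>0$ with the following property. Suppose that $y,h,f\in L^2(Q_1)$ and*
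$$
\partial_ty=\Delta_g(\mu y+h)+f,\qquad c_0\le\mu\le c_1,\qquad|\nabla g|\le\delta,\qquad[\mu-\mu_0]_1\le\delta,
$$
*for some constant $\mu_0\in[c_0,c_1]$. Then $E(y;\theta)\le\theta^{3/4}[y]_1+C([h]_1+[f]_1)$.*

*Proof.* Choose $\theta$ so that $E(y;\theta)\le\frac12\theta^{3/4}[y]_1$ for all solutions of $\partial_ty=\mu_0\Delta_\infty y$, all $\mu_0\in[c_0,c_1]$ and all admissible constant metrics.

If the statement fails, there are counterexamples with $\delta=1/k$, $C=k$ and $[y_k]_1=1$. Then $h_k,f_k\to0$ in $L^2$. Along a subsequence, $\mu_k\to\mu_0$ in measure, $g_k\to g_\infty$ in $W^{1,\infty}$ and $y_k\rightharpoonup y$, where $\partial_ty=\mu_0\Delta_\infty y$. Strong convergence in $Q_{1/2}$ will give a contradiction.

Let $\chi$ be a cut-off equal to $1$ on $Q_{1/2}$ and vanishing near the parabolic boundary. Set
$$
z_k=\chi\Big(\sqrt{\det g_k/\det g_\infty}\;y_k-y\Big).
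$$
Then $z_k\rightharpoonup0$ and
$$
\partial_tz_k-\Delta_\infty(\mu_kz_k)=e_k+b_k .
$$
Here $e_k\to0$ in $L^2_tH^{-2}_x$, $b_k$ is bounded in $L^2_tH^{-1}_x$, and both are supported in $\operatorname{supp}\chi$.

Let $\Psi_k$ solve $-\Delta_\infty\Psi_k=z_k$ in $B_1$, with zero boundary values. It is bounded in $L^2_tH^2_x\cap H^1_tL^2_x$, so it tends to $0$ in $L^2_tH^1_x$. Testing the equation with $\Psi_k$ gives
$$
\tfrac12\int|\nabla\Psi_k(0)|^2+\iint\mu_kz_k^2=\int\langle e_k+b_k,\Psi_k\rangle\,dt\to0 .\qquad∎
$$

**Proposition 3.3.** *There are $\delta_2,\gamma,C>0$ with the following property. If $u$ is a $\delta_2$-solution in $Q_1$ and $\min_i\langle u_i\rangle_1\le\delta_2$, then the parabolic $C^\gamma$ norm of $u$ in $Q_{1/2}$ is at most $C$.*

*Proof.* By symmetry we may assume that $\langle u_2\rangle_1\le\delta_2$.

*Step 1: a starting scale.* Consider a sequence of solutions with $\delta_2\to0$. By (2.6) and Lemma 2.4, a subsequence converges in $L^2(Q_{7/8})$ to a pair $(u_1,0)$. The limit solves $\partial_tu_1=\operatorname{div}(a_{11}'(u_1)\nabla u_1)$ in a constant metric. By (S1), it satisfies a uniform Hölder estimate in $Q_{3/4}$.

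Hence, for every $\varepsilon>0$, there are $\rho_0\le1/8$ and $\delta_2\le\varepsilon$ such that
$$
E(u_1;\rho_0)+E(u_2;\rho_0)+\langle u_2\rangle_{\rho_0}\le\varepsilon
$$
at every vertex in $Q_{1/2}$.

*Step 2: a recursion.* Fix such a vertex. Let $\theta$ be given by Lemma 3.2, and set
$$
m_i^k=\langle u_i\rangle_{\theta^k\rho_0},\qquad E_i^k=E(u_i;\theta^k\rho_0),\qquad\omega_i^k=\min\{(E_i^k)^\beta,\ E_i^k(m_i^k)^{\beta-1}\}.
$$
By **H3**, $|a_{ij}(x)-a_{ij}(m)|\le C\min\{|x-m|^\beta,|x-m|m^{\beta-1}\}$ on $(0,M]$. Therefore
$$
[a_{ij}(u_j)-a_{ij}(m_j^k)]_{\theta^k\rho_0}\le C\omega_j^k .
$$
Next,
$$
F_i(u)-F_i(m^k)=\mu_i(u_i-m_i^k)+m_i^k\big(a_{ij}(u_j)-a_{ij}(m_j^k)\big),
$$
where
$$
\mu_i=\int_0^1a_{ii}'\big(m_i^k+\vartheta(u_i-m_i^k)\big)\,d\vartheta+a_{ij}(u_j).
$$
The functions $\mu_i$ lie between two positive constants. Since $a_{ii}'$ and $a_{ij}$ are uniformly continuous on $[0,M]$, the $\mu_i$ are close to constants in quadratic mean when $E_1^k+E_2^k$ is small.

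So there is a fixed $\delta'>0$ such that, if $E_1^k+E_2^k+\varepsilon\le\delta'$, Lemma 3.2 gives
$$
E_i^{k+1}\le(\theta^{3/4}+C_1\varepsilon)E_i^k+C_1(\omega_j^k+\varepsilon\theta^k)m_i^k,\qquad|m_i^{k+1}-m_i^k|\le C_1E_i^k.\tag{3.1}
$$

*Step 3: iteration.* Put $\gamma=\beta/4$ and $L=2C_1/(\theta^\gamma-\theta^{1/2})$. We choose first $\eta_1$ small, then $\eta_2=\eta_1\min\{1,(2LM^\beta)^{-1}\}$, and finally $\varepsilon\le\eta_2$ small. We claim that
$$
S_i^k:=E_i^k-L\eta_j\theta^{\gamma k}m_i^k\le\varepsilon\theta^{k/2}.\tag{3.2}
$$
This holds for $k=0$. Assume it up to rank $k$. Then the excesses are at most $\varepsilon+L\eta_1M$, so (3.1) applies up to rank $k$. Its second inequality gives
$$
m_2^{l+1}\le(1+C_1L\eta_1\theta^{\gamma l})m_2^l+C_1\varepsilon\theta^{l/2}\qquad(l\le k).
$$
Hence $m_2^k\le C_2\varepsilon$, with $C_2$ independent of $k$ and $\varepsilon$.

The function $E\mapsto\min\{E^\beta,Em^{\beta-1}\}$ is increasing and subadditive. Therefore
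$$
\omega_i^k\le\big(\varepsilon^\beta+L\eta_j(m_i^k)^\beta\big)\theta^{\gamma k}\le\eta_i\theta^{\gamma k}.
$$
For $i=1$ the last inequality uses the choice of $\eta_2$, and for $i=2$ it uses $m_2^k\le C_2\varepsilon$. Inserting this bound in (3.1), we find
$$
S_i^{k+1}\le(\theta^{3/4}+C_1\varepsilon+C_1L\eta_1)E_i^k-(L\theta^\gamma-2C_1)\eta_j\theta^{\gamma k}m_i^k\le\theta^{1/2}S_i^k .
$$
This proves (3.2). Thus $E(u;\rho)\le C\rho^\gamma$ for $\rho\le\rho_0$, at every vertex in $Q_{1/2}$. Campanato's criterion concludes the proof. ∎

## 4 Regularity of bounded solutions

In this section we assume that $T^*<\infty$ and that the classical solution takes values in $(0,M]^2$. Vertices lie in $[T^*/2,T^*)\times\overline\Omega$. We decrease $r_0$ so that rescaling by any $\rho\le r_0$ produces a $\delta_2$-solution in $Q_2$.

### 4.1 Lower bound

**Lemma 4.1.** *Let $u$ be a $1$-solution in $Q_2$ with values in $(0,M]^2$. If $0<\vartheta\le1$ and $-1\le t_1\le t_2-\vartheta^2\le-\vartheta^2$, then*
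$$
\int_{B_\vartheta}u_i(t_2)\ge c(\vartheta,M)\int_{B_1}u_i(t_1).
$$

*Proof.* Let $\varrho(t)$ be affine, with $\varrho(t_1)=2$ and $\varrho(t_2)=\vartheta^2$. Put $\xi=(\varrho(t)-|x|^2)_+$ and $\zeta=\xi^3$. Since $|x|^2\ge\vartheta^2-\xi$ and $p_i$ lies between two positive constants,
$$
\partial_t\zeta+p_i\Delta_g\zeta\ge c|x|^2\xi-C\xi^2\ge c\vartheta^2\xi-C'\xi^2\ge-C''\zeta .
$$
Hence $\frac d{dt}\int u_i\zeta\ge-C\int u_i\zeta$, the integrals being taken with the Riemannian volume. ∎

**Proposition 4.2.** *The functions $u_1,u_2$ have a positive lower bound on $[0,T^*)\times\overline\Omega$.*

*Proof.* The last computation, used on $[0,T^*)$ with $\varrho\equiv r_0^2$, shows that $\langle u_i\rangle_{r_0}\ge c>0$ at every vertex.

Let $z$ be a vertex with $u_i(z)<\delta_2$. Let $\rho$ be the largest radius in $(0,r_0]$ for which $\langle u_i\rangle_\rho\le\delta_2$. Then $\langle u_i\rangle_\rho\ge m_0:=\min(c,\delta_2)$. Rescale $Q_\rho(z)$ to $Q_1$. By Proposition 3.3 and **H3**, the function $p_i(u)$ satisfies a uniform Hölder estimate in $Q_{1/2}$.

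Fix $r\le1/8$ with $8r^2M\le m_0$. At some time $t_1\in(-1,-4r^2]$, the mean of $u_i$ over $B_1$ is at least $m_0/2$. By Lemma 4.1,
$$
\sup_{B_{r/3}}u_i(-5r^2/2,\cdot)\ge c'>0 .
$$
The function $y=\sqrt{\det g}\,u_i$ solves an equation of the form (S2), with $a^{kl}=p_ig^{kl}$ and bounded lower order coefficients. Therefore $u_i(z)\ge c''>0$, with $c''$ independent of $z$. On $[0,T^*/2]$ the result follows from continuity. ∎

### 4.2 Hölder continuity

*Proof of Theorem 1.3.* Suppose that $T^*<\infty$ and that $u$ is bounded. By Proposition 4.2, $u$ takes values in a square $K=[c,M]^2\subset(0,\infty)^2$.

*Step 1: a strict supersolution.* Let $e'$ be the field satisfying (2.3), and let $\lambda$ be the eigenvalue of the other field. Extend the slope $e_2'/e_1'$ from $K$ to a smooth compactly supported function on $\mathbb R^2$. Let $w(u)$ be the value at $u_1=0$ of the integral curve through $u$. This is a Riemann invariant on $K$.

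By (2.3) and Lemma 2.2, $\mathrm D^2w(e',e')$ does not vanish. Changing the sign of $w$ if necessary, we assume that it is negative. For $\ell$ large, $W=-e^{-\ell w}$ then satisfies
$$
-\mathrm D^2W(\xi,J\xi)=\ell e^{-\ell w}\big[-\mathrm D^2w(\xi,J\xi)+\ell\lambda(\mathrm Dw\cdot\xi)^2\big]\ge c|\xi|^2\quad\text{on }K .
$$
Indeed, the first term in brackets is positive on the line where the second vanishes. By (2.4), the bounded function $Z=W(u)+Ct$ satisfies, for $C$ large,
$$
\partial_tZ-\operatorname{div}(\lambda(u)\nabla Z)\ge c|\nabla u|^2 .\tag{4.1}
$$

*Step 2: a good scale at every point.* We claim that there is $\rho_*>0$ such that, at every vertex, the hypotheses of Proposition 3.1 hold after rescaling by some $\rho\in[\rho_*,r_0]$.

Otherwise there are vertices $z_k$ at which they fail for all $\rho\in[k^{-k}/2,r_0]$. The function $I(\rho)=\inf_{Q_\rho(z_k)}Z$ is monotone and bounded. Hence one of the radii $\rho_k\in\{k^{-1},\dots,k^{-k}\}$ satisfies
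$$
I(\rho_k/k)-I(\rho_k)\le C/k .
$$
Rescale $Q_{\rho_k}(z_k)$ to $Q_1$. Denote the rescaled solution by $u^k$ and the rescaling of $Z-I(\rho_k)$ by $Z_k$. Then $Z_k$ is a bounded nonnegative supersolution, with $\inf_{Q_{1/k}}Z_k\to0$. By (S1), $Z_k\to0$ in $L^2(Q_{3/4})$.

By (2.6), $\nabla u^k$ is bounded in $L^2(Q_{3/4})$, and so is $\nabla\lambda(u^k)$. For a smooth $\chi\ge0$ compactly supported in the interior of $Q_{3/4}$, inequality (4.1) gives
$$
c\iint\chi|\nabla u^k|^2\le-\iint Z_k\big(\partial_t\chi+\lambda\Delta_g\chi+\nabla\lambda\cdot\nabla\chi\big)\to0 .
$$
By Lemma 2.4, a subsequence of $u^k$ converges in $L^2(Q_{1/2})$. The limit does not depend on $x$, and by the equation it does not depend on $t$ either. So $E(u^k;1/2)\to0$, and the hypotheses of Proposition 3.1 hold at scale $\rho_k/2$ for large $k$. This is a contradiction.

*Step 3: conclusion.* Proposition 3.1 now gives $E(u;\rho)\le C\rho^{1/2}$ for $\rho\le\rho_*$, at every vertex of each chart. By Campanato's criterion, $u$ is uniformly Hölder continuous up to $T^*$. This contradicts (S4). ∎

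## 5 Duality estimate and confinement

From now on we make the assumptions of Theorem 1.2, and we suppose that $T^*<\infty$. We may take $\sigma\ge\alpha$. Multiplying $u_1$ and $u_2$ by constants, we also assume that $A_{12}=A_{21}=1$. We put
$$
b_i=(1+\alpha)A_{ii}\in[0,1),\qquad f_i=1-b_i,\qquad\kappa=\frac{f_2+\alpha}{f_1+\alpha}.
$$

### 5.1 Duality estimate

A bar denotes the mean over $\Omega$. With Neumann conditions, define
$$
\mathcal Kf=(-\Delta)^{-1}(f-\bar f)+C_\Omega\bar f .
$$
The Neumann Green function is bounded below. We can therefore choose $C_\Omega$ so that the symmetric operator $\mathcal K$ preserves nonnegativity. The potentials $\Phi_i=\mathcal Ku_i\ge0$ satisfy
$$
\Delta\Phi_i=\bar u_i-u_i,\qquad\partial_t\Phi_i=\bar F_i-F_i+\mathcal KR_i,\qquad\partial_n\Phi_i=0 .\tag{5.1}
$$

**Proposition 5.1.** *The quantities $\bar u_i$, $\int_0^t\bar F_i$ and $\|\Phi_i\|_{L^\infty(\Omega)}$ are bounded on $[0,T^*)$. In each chart, the mean of $u_i(t)$ over a ball of radius $r\le r_0$ is at most $Cr^{-2}$.*

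*Proof.* Since $R_i\le r_iu_i$, the masses are bounded. Since $\alpha\le1$, so are the integrals $\int p_i$. By (5.1),
$$
\frac12\frac d{dt}\int u_i\Phi_i+\int u_i^2p_i\le C\bar F_i+r_i\int u_i\Phi_i .
$$
Young's inequality gives $C\bar F_i\le\frac12\int u_i^2p_i+C'\int p_i$. Grönwall's lemma then bounds $\iint u_i^2p_i$, and hence $\int_0^t\bar F_i$.

The pointwise inequality $\partial_t\Phi_i\le\bar F_i+r_i\Phi_i$ now bounds $\Phi_i$. The last assertion follows by testing the first equation in (5.1) with a cut-off at scale $r$. ∎

### 5.2 The slow Riemann invariant

For $M$ large, $v=u/M$ solves
$$
\partial_tv=M^\alpha\Delta F^\varepsilon(v)+R/M,\qquad\varepsilon_i=D_iM^{-\alpha}.
$$
Set $X=v_1^\alpha$ and $Y=v_2^\alpha$. Conjugating $\mathrm DF^\varepsilon$ by $\operatorname{diag}(v_1,v_2)$ gives the matrix
$$
\mathcal J=\begin{pmatrix}\varepsilon_1+b_1X+Y&\alpha Y\\ \alpha X&\varepsilon_2+X+b_2Y\end{pmatrix}.
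$$
Let $\tau$ be the larger root of
$$
\alpha\tau^2-(\varepsilon_2-\varepsilon_1+f_1X-f_2Y)\tau-\alpha XY=0.\tag{5.2}
$$
The eigenvalues and eigenvectors of $\mathrm DF^\varepsilon$ are
$$
\lambda_+=\mathcal J_{11}+\alpha\tau,\qquad\lambda:=\lambda_-=\mathcal J_{22}-\alpha\tau=\mathcal J_{11}-\frac{\alpha XY}{\tau},\tag{5.3}
$$
$$
e_+=(v_1Y,\,v_2\tau),\qquad e_-=(v_1\tau,\,-v_2X).
$$
The derivatives along these fields are $\alpha Y(X\partial_X+\tau\partial_Y)$ and $\alpha X(\tau\partial_X-Y\partial_Y)$ respectively.

The function $\tau$ is positive and smooth in $(X,Y,\varepsilon)$ near every point with $X>0$, $Y\ge0$ and $\varepsilon=0$. Let $X=\Gamma_\varepsilon(Y;\xi)$ be the integral curve of $e_+$ defined by
$$
\frac{dX}{dY}=\frac X\tau,\qquad X(0)=\xi>0 .
$$

**Lemma 5.2.** *The curves $\Gamma_0(\cdot\,;\xi)$ are global and lie in $\{X>\kappa Y\}$, where $\tau>Y$. As $\xi\to0$, $\Gamma_0(Y;\xi)\to\kappa Y$ uniformly on $[0,1]$.*

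*Proof.* Let $\varepsilon=0$. At $\tau=Y$, the polynomial (5.2) equals $(f_1+\alpha)Y(\kappa Y-X)$. Thus $\tau=Y$ on the ray $X=\kappa Y$, which is an integral curve, and $\tau>Y$ when $X>\kappa Y$.

The function $\tau$ is homogeneous of degree one, so $X/\tau$ is bounded in this sector. The curves are therefore global, and $\Gamma_0(Y;\xi)=\xi\,\Gamma_0(Y/\xi;1)$. Along a curve,
$$
\frac{d\log(X/Y)}{d\log Y}=\frac Y\tau-1 .
$$
The right-hand side is a continuous function of $X/Y$, negative for $X/Y>\kappa$. Hence $X/Y\to\kappa$ as $Y\to\infty$, and the last assertion follows by scaling. ∎

Fix $\eta\in(0,1)$. For $M$ large, consider the strip
$$
\Sigma=\{0\le Y\le1,\ \Gamma_\varepsilon(Y;\eta)\le X\le\Gamma_\varepsilon(Y;2\eta)\},
$$
and define $w$ near $\Sigma$ by $w(\Gamma_\varepsilon(Y;\xi),Y)=\xi$. This is a Riemann invariant for $\lambda$. In the rest of this section, constants may depend on $\eta$ but not on $M$.

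By smooth dependence on parameters, $w$, $\tau$ and $\lambda_\pm$ have bounded derivatives in $(X,Y)$ on $\Sigma$. The quantities $X$, $\tau-Y$, $\lambda_+-\lambda$ and $\omega:=\alpha X\partial_Xw$ are bounded below by a positive constant. Moreover,
$$
v_1\partial_{v_1}w=\omega,\qquad v_2\partial_{v_2}w=-\frac{\omega Y}\tau,\qquad\mathrm Dw\cdot e_-=\omega\Big(\tau+\frac{XY}\tau\Big)\ge c.\tag{5.4}
$$

**Lemma 5.3.** *There is $\ell>0$ such that, for $M$ large, $\mathcal Q(\xi,\xi)\le\ell\lambda(\mathrm Dw\cdot\xi)^2$ on $\Sigma\cap\{Y>0\}$, for all $\xi\in\mathbb R^2$.*

*Proof.* Put $\iota=1$ if $\alpha<1$, and $\iota=2$ if $\alpha=1$. In view of (5.4) and Young's inequality, it suffices to show that
$$
\mathcal Q(e_+,e_+)\le-cY^\iota,\qquad\mathcal Q(e_+,e_-)^2\le C\lambda Y^\iota,\qquad|\mathcal Q(e_-,e_-)|\le C\lambda .\tag{5.5}
$$
We use Lemma 2.2 with $e'=e_+$ and $e=e_-$.

*First bound.* Direct differentiation gives
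$$
\begin{aligned}
\mathrm D^2F_1^\varepsilon(e_+,e_+)&=\alpha v_1Y\big[b_1XY+2Y\tau-(1-\alpha)\tau^2\big],\\
\mathrm D^2F_2^\varepsilon(e_+,e_+)&=\alpha v_2Y\big[b_2\tau^2+2X\tau-(1-\alpha)XY\big].
\end{aligned}
$$
By (5.4), $\mathrm Dw\cdot\mathrm D^2F^\varepsilon(e_+,e_+)=\alpha\omega Y\mathcal C$, where
$$
\mathcal C=(1+f_2)Y\tau-(1+f_1)XY-(1-\alpha)\big(\tau^2-XY^2/\tau\big).
$$
For $\varepsilon=0$, equation (5.2) reads $X=\tau(\alpha\tau+f_2Y)/(f_1\tau+\alpha Y)$. Substituting, we obtain
$$
\mathcal C=-\frac{(\tau-Y)\,\mathcal B}{f_1\tau+\alpha Y},\qquad\mathcal B=(1-\alpha)(f_1\tau^2+f_2Y^2)+\big(\alpha(2-\alpha)-f_1f_2\big)\tau Y .
$$

Suppose that $\alpha<1$. Then $\mathcal B>0$ at $Y=0$. For $Y>0$, the arithmetic-geometric mean inequality gives
$$
\mathcal B\ge\tau Y\Big[1-\big(\sqrt{f_1f_2}-1+\alpha\big)^2\Big]>0 .
$$
So $\mathcal C<0$ on the compact strip when $\varepsilon=0$, and $\mathcal C\le-c$ for $M$ large.

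Suppose that $\alpha=1$. Then $\mathcal C/Y=(1+f_2)\tau-(1+f_1)X$ is smooth up to $Y=0$. For $\varepsilon=0$ it equals
$$
-\frac{(1-f_1f_2)\,\tau(\tau-Y)}{f_1\tau+Y},
$$
which is negative because $f_1f_2<1$ by (1.4). So $\mathcal C\le-cY$ for $M$ large. In both cases the first bound in (5.5) follows.

*Other bounds.* We have $\lambda=P/\lambda_+$, where
$$
P=(\varepsilon_1+b_1X+Y)(\varepsilon_2+X+b_2Y)-\alpha^2XY .
$$
This is a quadratic polynomial in $(X,Y)$ with nonnegative coefficients. Hence $X\partial_XP$ and $Y\partial_YP$ lie in $[0,2P]$, and $|\mathrm D\lambda\cdot e_\pm|\le C\lambda$. Also $\mathrm D^2w(e_-,e_-)$ is bounded, because $v_i\partial_{v_i}$ preserves smooth functions of $(X,Y)$. This proves the third bound.

We also have $|\mathrm D\lambda\cdot e_+|\le CY$. Therefore $|\mathrm D\lambda\cdot e_+|^2\le C\lambda Y$, which gives the second bound when $\alpha<1$.

When $\alpha=1$, we use
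$$
P\ge\varepsilon_1X+b_1X^2+b_2Y^2,\qquad\partial_YP=\varepsilon_2+b_2\varepsilon_1+b_1b_2X+2b_2Y .
$$
Since $\varepsilon_2/\varepsilon_1$ is fixed and $X\ge\eta$, we have $(\partial_YP)^2\le CP$. Thus $|\mathrm D\lambda\cdot e_+|\le CY(P+\partial_YP)\le CY\sqrt\lambda$, as required. ∎

### 5.3 Application to the system

Let $M(t)$ be the maximum of $\max(u_1,u_2)$ on $[0,t]\times\overline\Omega$.

**Proposition 5.4.** *If $M(t_0)\to\infty$ as $t_0\to T^*$, then*
$$
\sup_{[0,t_0]\times\Omega}|u_1^\alpha-\kappa u_2^\alpha|=o\big(M(t_0)^\alpha\big).
$$

*Proof.* Fix $\eta$. Take $M=M(t_0)$, $\Lambda=M^\alpha\lambda(v)$ and $\mathcal L=\partial_t-\Lambda\Delta$. The differential inequalities below hold at points where $0<t\le t_0$ and $(X,Y)\in\Sigma$.

*Step 1: a subsolution up to the reaction.* By (5.4) and the growth assumption, $\mathrm Dw\cdot R/M\le C(1+M^\sigma Y)$. Identity (2.5) and Lemma 5.3 then give
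$$
\mathcal L\,e^{\ell w}\le C_1(1+M^\sigma Y).\tag{5.6}
$$

*Step 2: absorbing the reaction.* We construct a function $\Theta$, bounded independently of $M$, such that
$$
\partial_n\Theta=0,\qquad\mathcal L\Theta\ge cM^{1+\alpha}Y.\tag{5.7}
$$
By (5.1) and (5.3),
$$
\mathcal L\Phi_i=u_i(\Lambda-p_i)+\bar F_i+\mathcal KR_i-\Lambda\bar u_i,
$$
$$
\Lambda-p_1=\alpha M^\alpha X(A_{11}-Y/\tau),\qquad p_2-\Lambda=\alpha M^\alpha(\tau-A_{22}Y).
$$
Proposition 5.1 gives $\mathcal KR_i\le C$ and $|\mathcal KR_i|+\Lambda\bar u_i\le CM^\sigma$.

If $A_{11}=0$, take $\Theta_0=-\Phi_1$. Then $\mathcal L\Theta_0\ge cM^{1+\alpha}Y-\bar F_1-C$.

If $A_{11}>0$, take $\Theta_0=\Phi_1-L\Phi_2$. Then
$$
\mathcal L\Theta_0\ge\alpha M^{1+\alpha}\big[v_1X(A_{11}-Y/\tau)+Lv_2(\tau-A_{22}Y)\big]-L\bar F_2-C(1+L)M^\sigma .
$$
The first term in brackets is bounded below by a positive constant where $Y/\tau\le A_{11}/2$. Elsewhere $v_2\ge c$, and everywhere $\tau-A_{22}Y\ge c$. So the bracket is at least $c$ for a fixed large $L$. Since $\sigma<1+\alpha$, the last term is absorbed for $M$ large.

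In both cases, $\Theta=\Theta_0+C\int_0^t(1+\bar F_1+\bar F_2)$ satisfies (5.7). It is bounded by Proposition 5.1.

*Step 3: comparison.* By (5.6) and (5.7), for a suitable $C_2$ the function
$$
\Xi=e^{\ell w}-C_2M^{\sigma-1-\alpha}\Theta-2C_1t
$$
satisfies $\mathcal L\Xi<0$ and $\partial_n\Xi=0$. Choose $t_*\in(0,T^*)$, independent of $M$, with
$$
4C_1(T^*-t_*)<e^{2\ell\eta}-e^{\ell\eta}.
$$
For $M$ large, we have $X<\eta$ on $[0,t_*]$.

Suppose that $X=\Gamma_\varepsilon(Y;2\eta)$ somewhere, for the first time at $t_1\in(t_*,t_0]$. Consider the maximum of $\Xi$ over the compact set of points of $[t_*,t_1]\times\overline\Omega$ where $(X,Y)\in\Sigma$. If $w>\eta$ at a maximum point, then this point has $t>t_*$ and is a local maximum in $[t_*,t_1]\times\overline\Omega$. This gives $\mathcal L\Xi\ge0$, also on $\partial\Omega$ thanks to the Neumann condition, which is impossible. So the maximum is attained where $w=\eta$, and
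$$
e^{2\ell\eta}\le e^{\ell\eta}+CM^{\sigma-1-\alpha}+2C_1(T^*-t_*).
$$
This is false for $M$ large.

Thus $X<\Gamma_\varepsilon(Y;2\eta)$ on $[0,t_0]\times\overline\Omega$. Letting $t_0\to T^*$ and then $\eta\to0$, Lemma 5.2 gives $\sup(X-\kappa Y)\le o(1)$. Exchanging the species replaces $\kappa$ by $1/\kappa$ and gives the opposite inequality. ∎

## 6 Proof of the main Theorem

Suppose that $T^*<\infty$. Condition (1.4) implies condition (a), so $u$ is unbounded by Theorem 1.3. Write $|a|_\infty=\max(|a_1|,|a_2|)$. Choose $t_k\to T^*$ and $x_k\in\overline\Omega$ such that
$$
|u(t_k,x_k)|_\infty=M(t_k)=:M_k\to\infty .
$$
In a chart around $x_k$, set
$$
v^k(t,x)=M_k^{-1}u(t_k+M_k^{-\alpha}t,\ x_k+x).
$$
For large $k$, this function maps $Q_{r_0}$ into $(0,1]^2$, and $|v^k(0)|_\infty=1$. It solves the system with flux $F^{\varepsilon^k}$, where $\varepsilon^k\to0$. Its reaction terms are bounded by $CM_k^{\sigma-\alpha}v_i^k$.

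*Step 1: choice of a scale.* Since $\sigma-\alpha<1$, we can fix $\gamma_0$ with $(\sigma-\alpha)/2<\gamma_0<1/2$. Put $\hat\rho_k=M_k^{-\gamma_0}$. By Proposition 5.1,
$$
|\langle v^k\rangle_{\hat\rho_k}|_\infty\le CM_k^{2\gamma_0-1}\to0 .
$$
On the other hand, $|\langle v^k\rangle_\rho|_\infty\to1$ as $\rho\to0$. By continuity, there is $\rho_k<\hat\rho_k$ with $|\langle v^k\rangle_{\rho_k}|_\infty=1/2$.

We rescale parabolically by $\rho_k$ and keep the notation $v^k$. We obtain $\nu_k$-solutions on cylinders exhausting $(-\infty,0]\times\mathbb R^N$, with
$$
\nu_k=C\big(\hat\rho_k+\hat\rho_k^{\,2}M_k^{\sigma-\alpha}\big)\to0,\qquad|v^k(0)|_\infty=1,\qquad|\langle v^k\rangle_1|_\infty=\tfrac12 .\tag{6.1}
$$

*Step 2: passage to the limit.* By Proposition 5.4, $(v_1^k)^\alpha-\kappa(v_2^k)^\alpha\to0$ uniformly. Hence
$$
\tilde y_k=\big[\kappa^{-1/2}(v_1^kv_2^k)^{\alpha/2}\big]^{1/\alpha}
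$$
satisfies $\tilde y_k-v_2^k\to0$ uniformly. By (2.2), (2.6) and Remark 2.5, the gradient of $(v_1^kv_2^k)^{\alpha/2}$ is bounded in $L^2(Q_r)$ for every $r$. Since $1/\alpha\ge1$, the same holds for $\nabla\tilde y_k$.

By Lemma 2.4, a subsequence of $v^k$ converges in every $L^2(Q_r)$ to $(\kappa^{1/\alpha}y,\,y)$, where $0\le y\le1$ and $\nabla y\in L^2_{loc}$. Passing to the limit in the second equation gives
$$
\partial_ty=(\kappa+A_{22})\,\Delta_\infty y^{1+\alpha}\qquad\text{in }(-\infty,0]\times\mathbb R^N .
$$
After a linear change of variables, (S3) shows that $y$ is constant. Thus $v^k\to a$ in $L^2(Q_1)$, where $a$ is a constant vector on the ray $a_1^\alpha=\kappa a_2^\alpha$. By (6.1), $|a|_\infty=1/2$. In particular, $a\in(0,\infty)^2$.

*Step 3: conclusion.* We have $\langle v^k\rangle_1\to a$ and $E(v^k;1)+\nu_k\to0$. By Remark 2.5, Proposition 3.1 applies with constants independent of $k$. It gives $v^k(0)\to a$, which contradicts $|v^k(0)|_\infty=1$. Therefore $T^*=+\infty$. ∎
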